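# Irreducible representations of braid groups below exponential dimension

Claude

*Autonomous unpublished manuscript*

*A Katz-type reduction theorem for symmetric KZ-type equations*

**Abstract.** For $n\ge100$ we classify the irreducible representations of the braid group $B_n$ of dimension at most $2^{n/20}$, over any algebraically closed field. Up to a character, each arises by one explicit integral transform from a unique irreducible representation of a framed braid group on at most $\log_2(\dim)$ strands. The classification was previously known up to dimension $n+1$. We deduce two conjectures of Sysoeva. We also prove an analogue of Katz's theorem on rigid local systems up to dimension about $n^3/6$.

## 1. Introduction

### 1.1 Background

Katz [K] proved that every irreducible rigid local system on a punctured line is obtained from rank one by twists and middle convolutions. Haraoka [H] extended middle convolution to KZ-type equations
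$$\frac{\partial u}{\partial x_i}=\sum_{j\ne i}\frac{A_{ij}}{x_i-x_j}\,u\qquad(1\le i\le n).$$
Oshima [O] determined its effect on their local data. In [O, §7.3] he asks which of these equations can be reduced to simpler ones by such integral transformations.

If the equation is $S_n$-equivariant, as the original KZ equation on a tensor power is, its monodromy is a representation of $B_n$. We prove a reduction theorem for all irreducible representations of $B_n$ below an exponential bound. The one-variable middle convolution is replaced by a single transform in all the variables.

The best previous results known to me are the following, over $\mathbb C$ and for large $n$.

- Formanek [F] classified the irreducible representations of dimension less than $n$. Dimension $n$ was settled in [S2, FLSV]. Up to a character, one finds only the composition factors of the Burau representation and the Tong–Yang–Ma representation.
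- Sysoeva [S3] excluded dimension $n+1$. Larsen and Rowell [LR] excluded *unitary* representations of dimensions $n+1,\dots,2n-9$.
- Sysoeva [S1] conjectured that, for fixed $c$ and large $n$, no irreducible representation has dimension $n+c$ (for $c\ge1$) or has $\operatorname{rank}(\sigma_1-1)=c$ (for $c\ge 3$). In [S3] she describes the classification between dimensions $n$ and $\binom n2$ as wide open.

### 1.2 Seeds and standard modules

Let $\Bbbk$ be an algebraically closed field. All modules are finite-dimensional, $n\ge2$, and $[n]=\{1,\dots,n\}$. Let $\sigma_i$ be the Artin generators and $\chi_\alpha$ the character $\sigma_i\mapsto\alpha$.

Call $I\subset[n-1]$ *sparse* if it contains no two consecutive integers. For such $I$ put
$$u_I=\prod_{i\in I}(\sigma_i-1).$$
Up to conjugacy, $u_I$ depends only on $|I|$. The **degree** of a nonzero module $V$ is the largest $|I|$ with $u_IV\ne0$.

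Let $\mathrm{Fr}_{a,b}$ be the space of distinct points $t_1,\dots,t_a,s_1,\dots,s_b\in\mathbb C$, each labelled by a nonzero complex number, modulo $S_a\times S_b$. Its fundamental group $\Gamma_{a,b}$ is a two-coloured framed braid group. A *framing loop* turns one label once around $0$.

A **seed of size $d$** consists of a pair $(a,b)$ with $a+b=d$ and an irreducible representation $\rho$ of $\Gamma_{a,b}$ in which the framing loops at the $s_j$ have no eigenvalue $1$.

Let $U_n$ be the space of monic squarefree polynomials of degree $n$, so that $\pi_1U_n=B_n$. For $f\in U_n$, let $T_f$ be the space of unlabelled configurations $(t,s)$ in which every $s_j$ is a root of $f$. Let $\iota:T_f^\circ\to T_f$ be the open subset where no $t_i$ is a root. Labelling $t_i$ by $f(t_i)$ and $s_j$ by $f'(s_j)$ defines $\mathrm{ev}_f:T_f^\circ\to\mathrm{Fr}_{a,b}$. For any representation $\rho$ of $\Gamma_{a,b}$ put
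$$H^q(f)=H^q_c(T_f,\,R\iota_*\mathrm{ev}_f^*\rho).$$
Motions of the roots extend to isotopies of $\mathbb C$, so these spaces form local systems on $U_n$. The **standard module** is $\mathrm{St}_n(\rho)=H^a(f)$.

Over $\mathbb C$, this is the space of cycles for Selberg-type integrals
$$\int\prod_i f(t_i)^{\alpha_i}\prod_j f'(s_j)^{\beta_j}\,\varphi(t,s)\,dt,$$
where $\varphi$ is a multivalued function of $d$ variables only. Seeds of size one give the reduced Burau and Tong–Yang–Ma representations. One-dimensional seeds with $b=0$ give versions of Lawrence's representations [L].

### 1.3 Results

**Theorem A.** *Let $n\ge4d+1$. For each seed $\rho$ of size $d$, the module $\mathrm{St}_n(\rho)$ has a unique maximal submodule. Let $V_n(\rho)$ be the quotient. Then $\rho\mapsto V_n(\rho)$ is a bijection, on isomorphism classes, from seeds of size $d$ to irreducible $B_n$-modules of degree $d$. Moreover*
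$$\binom da\binom{n-2d}{d}\ \le\ \frac{\dim V_n(\rho)}{\dim\rho}\ \le\ \binom nb\binom{n+a-2}{a}.\tag{1}$$

For fixed $d$, both bounds are asymptotic to $n^d/(a!\,b!)$.

**Theorem B.** *Let $n\ge100$, and let $V$ be an irreducible $B_n$-module with $\dim V\le2^{n/20}$. Then*
$$V\cong\chi_\alpha\otimes V_n(\rho)$$
*for a unique $\alpha\in\Bbbk^*$ and a unique seed $\rho$ of size at most $(n-1)/4$. This size is at most $\log_2\dim V$.*

Let $\omega_j=(\sigma_1\cdots\sigma_{j-1})^j$ be the local monodromy where $j$ points collide.

**Corollary C.** *Let $n\ge500$.*

1. *An irreducible module of dimension less than $\binom{n-6}3$ has a seed of size at most $2$. Its dimension lies in*
$$\{1\}\ \cup\ [n-2,\,n]\ \cup\ \Big[\tbinom{n-4}2,\tbinom n2\Big]\ \cup\ \Big[2\tbinom{n-4}2,2\tbinom n2\Big].$$
2. *No irreducible module has $3\le\operatorname{rank}(\sigma_1-1)\le(n-8)/2$. Together with part 1, this proves both conjectures of Sysoeva.*
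3. *Let $\Bbbk=\mathbb C$. Irreducible modules of dimension less than $\binom{n-6}3$ are rigid: only finitely many have prescribed eigenvalues for $\sigma_1,\omega_3,\omega_6$. If these eigenvalues are roots of unity, the module is of geometric origin.*

Every irreducible representation of $B_d$ is a seed, so the classification cannot be made more explicit in general.

The exponent $1/20$ is not optimized, but it cannot be replaced by $1/2$. Indeed, in the complex spin representation of dimension $2^{\lfloor (n-1)/2\rfloor}$, the first $\lfloor n/2\rfloor-1$ odd generators take their two eigenvalues independently. So no twist of it has small degree. Equations without $S_n$-symmetry are not treated here.

### 1.4 Method and credit

We take the Fourier transform of the intersection complex of $V$ on the vector space of polynomials. For representations of the symmetric group this transform was computed by Dobrovolska [D]. For an arbitrary braid representation, we show that small degree confines the transform to a small secant variety, where it is described by a seed.

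We compute Morse groups on the real-rooted locus, following Kapranov and Schechtman [KaS]. The projective duality in §4 is classical; see [LS]. Section 6 shows that small dimension forces small degree, by an argument inspired by the theory of FI-modules [CE].

## 2. Cycles in the standard modules

Take $f=(x-1)\cdots(x-n)$. By Poincaré duality, $\mathrm{St}_n(\rho)$ is the $a$-th homology of $T_f^\circ$ with coefficients in $\mathrm{ev}_f^*\rho$, computed with locally finite chains that are relatively compact in $T_f$. Thus the points $t_i$ may run along arcs ending at roots.

Call $I\subset[n-2]$ *spaced* if the blocks $\{i,i+1,i+2\}$, $i\in I$, are disjoint. There are $\binom{n-2d}d$ spaced sets of size $d$. Order them by comparing their increasing enumerations term by term. A block contains at most one element of a spaced set. Hence
$$\text{unless } I'\ge I,\text{ some element of } I' \text{ lies outside all blocks of } I.\tag{2}$$

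**Lemma 1.** *Let $n\ge3d$. The common kernel on $\mathrm{St}_n(\rho)$ of the $u_I$ with $|I|=d$ has codimension at least $\binom da\binom{n-2d}d\dim\rho$.*

*Proof.* Let $I$ be spaced of size $d$, and let $A\subset I$ have size $a$. For $i\in A$, let a $t$-point run over the interval $(i+1,i+2)$. For $i\in I\setminus A$, put an $s$-point at $i+1$. With a coefficient vector $v$ in the fibre of $\rho$, this defines a class $w(I,A,v)$.

If $j$ lies outside all blocks of $I$, then $\sigma_j$ fixes this class. Indeed, it does not move the cycle, and the labels have winding number zero during the half twist. By (2), $u_{I'}w(I,A,v)=0$ unless $I'\ge I$.

For $i\in A$, the operator $\sigma_i-1$ replaces the interval $(i+1,i+2)$ by $(i,i+1)$. For $i\in I\setminus A$, the braid $\sigma_i$ moves the $s$-point to $i$. In both cases the coefficients change by an isomorphism.

For $A'\subset I$ of size $a$, consider the configurations with $t$-points on the vertical lines $\operatorname{Re}t=i+\frac12$, $i\in A'$, and $s$-points at $I\setminus A'$. They form a closed contractible submanifold of $T_f$ contained in $T_f^\circ$. Its intersection with $u_Iw(I,A,v)$ is zero if $A'\ne A$, and recovers $v$ if $A'=A$.

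Given a sum $\sum w(I,A,v_{I,A})$ with some nonzero coefficient, take a minimal $I$ that has one. Then $u_I$ does not kill the sum. ∎

## 3. Morse groups on the space of polynomials

We use perverse sheaves with coefficients in $\Bbbk$ as in [BBD, KS]. The singular support of a subquotient of a perverse sheaf $F$ is contained in $SS(F)$. We also use the following standard fact [GM; KS, Chapters 8–10].

**(M)** Suppose $SS(F)$ lies in the union of the conormal bundles of a stratification. Let $q$ be a holomorphic function on a normal slice to a stratum $X$, vanishing at the base point. Suppose $dq$ at that point is not a limit of conormal vectors to other strata. Then the stalk there of $R\Gamma_{\{\operatorname{Re}q\ge0\}}$, applied to the perverse restriction of $F$ to the slice, is concentrated in degree $0$. It is exact in $F$. It is nonzero exactly when the conormal variety of $X$ lies in $SS(F)$.

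Let $E$ be the vector space of polynomials $f=f_0x^n+\dots+f_n$. The **type** of $f\ne0$ is $\tau=(\lambda,\ell)$. Here $\lambda=(\lambda_1,\dots,\lambda_r)$ lists the multiplicities $\lambda_i\ge2$ of the multiple roots in $\mathbb C$, and $\ell=n-\deg f$ is the multiplicity of the root $\infty$. Polynomials of type $\tau$ form a smooth irreducible stratum $X_\tau$. The open stratum is $E^\circ=\mathbb C^*\times U_n$, and its inclusion $j$ into $E$ is affine.

Near a point of $X_\tau$, the stratified space $E$ is the product of $X_\tau$ with $\mathfrak h/W$. Here $W$ is the product of the groups $S_{\lambda_i}$ and the group of signed permutations of $\ell$ letters, and $\mathfrak h$ is its reflection representation. The coordinates on $\mathfrak h$ are the centred roots in each finite cluster, and the square roots of $1/x$ for the roots $x$ near $\infty$.

For a $B_n$-module $N$ and $\kappa\in\Bbbk^*$, let $N_\kappa$ be the local system on $E^\circ$ with monodromy $N$ along $U_n$ and $\kappa$ along $\mathbb C^*$. Put $IC(N_\kappa)=j_{!*}N_\kappa[n+1]$.

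Consider a perverse subsheaf $F\subset Rj_*N_\kappa[n+1]$. By the local product structure, $SS(F)$ lies over $E\setminus0$ in the union of the conormal bundles of the $X_\tau$. We say that $\tau$ **occurs** in $F$ if the conormal variety of $X_\tau$ lies in $SS(F)$.

In the hyperplane $\mathcal H=\{f(-1)=1\}$, let $\Delta$ be the set of polynomials with roots $0<x_1\le\dots\le x_n\le\infty$. Put $x_{n+1}=\infty$. For $S\subset[n]$, let $\Delta_S$ be the face on which $x_i=x_{i+1}$ exactly for $i\in S$. Define $\Phi_S(F)$ to be the stalk along $\Delta_S$ of $R\Gamma_\Delta(F|_{\mathcal H}[-1])$. For $S\subset[n-1]$, write $\Phi_S(N)=\Phi_S(IC(N_\kappa))$.

**Lemma 2.**

(a) *$\Phi_S(F)$ is concentrated in degree $0$ and is exact in $F$. It is nonzero exactly when the type of $\Delta_S$ occurs in $F$.*

(b) *$\Phi_\emptyset(F)\subset N$ is the generic stalk of $F$. For $S'\subset S$ there are natural inclusions $\Phi_S(F)\subset\Phi_{S'}(F)$.*

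(c) *The subspace $\Phi_S(N)\subset N$ depends only on the action of the $\sigma_i$ with $i\in S$. It is functorial and preserves surjections. If $S$ is sparse, it equals $u_SN$.*

(d) *If $i\in[n-1]$ has distance at least $2$ from $S$ and $\Phi_{S\cup\{i\}}(N)=0$, then $\sigma_i$ acts trivially on $\Phi_S(N)$.*

*Proof.* (a) Near $\Delta_S$, the set $\Delta$ is the product of a real form of the stratum with $\mathfrak h_{\mathbb R}/W$. So we may work on $\mathfrak h/W$, where our sheaves are conic. Let $q$ be a $W$-invariant quadratic form that is positive definite on $\mathfrak h_{\mathbb R}$.

We check the hypothesis of (M). If it failed, there would be linear combinations of the basic invariants tending to $q$, each with a nonzero critical point on some intersection of reflecting hyperplanes, and these points would tend to $0$. By invariance they are critical points on $\mathfrak h$. But a function close to $q$ has only one critical point near $0$, and $0$ is critical for every invariant function. This is a contradiction.

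It remains to compare the open sets
$$\{\operatorname{Re}q<0\}=\{|\operatorname{Re}y|<|\operatorname{Im}y|\}\quad\subset\quad\{\operatorname{Im}y\ne0\}=\mathfrak h\setminus\mathfrak h_{\mathbb R}.$$
Scaling $\operatorname{Re}y$ by positive numbers commutes with $W$ and preserves the strata. Each orbit in the larger set meets the smaller one in a nonempty contractible set. So their quotients by $W$ have the same cohomology with coefficients in $F$ [KS, §3.7]. Hence $\Phi_S(F)$ is the group in (M).

(b) For $Rj_*N_\kappa[n+1]$, every $\Phi_S$ equals $N$ and the generization maps are identities. Now apply exactness to the subsheaf $F$.

(c) The local fundamental group of $E^\circ$ near $\Delta_S$ is generated by the $\sigma_i$ with $i\in S$. Intermediate extension is a local functor that preserves surjections. If $S$ is sparse, the discriminant has normal crossings along $\Delta_S$. The last assertion is then the usual description of the intermediate extension [GGM].

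(d) The normal slice at $\Delta_{S\cup\{i\}}$ is $\mathfrak h/W\times\mathbb C$, where $W$ belongs to $S$. Take sections supported on $\mathfrak h_{\mathbb R}/W$ in the first factor. This gives a complex on $\mathbb C$, locally constant off $0$, with generic stalk $\Phi_S(N)$ and monodromy $\sigma_i$. Its vanishing cycles at $0$ are $\Phi_{S\cup\{i\}}(N)$. If they vanish, the monodromy is trivial. ∎

If $\Delta_S$ has type $(\lambda,\ell)$, then $S$ contains a sparse subset of $[n-1]$ of size $\sum\lfloor\lambda_i/2\rfloor+\lfloor\ell/2\rfloor$. Lemma 2 therefore gives the key bound:
$$(\lambda,\ell)\text{ occurs in }IC(N_\kappa)\quad\Longrightarrow\quad\sum_i\lfloor\lambda_i/2\rfloor+\lfloor\ell/2\rfloor\le\deg N.\tag{3}$$

## 4. The Fourier transform

A complex on a vector bundle is *monodromic* if it is locally constant on $\mathbb C^*$-orbits. We use the following properties of the Fourier–Sato transform $\mathfrak F$ [B; KS, §§3.7, 5.5, 10.3].

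- Suitably shifted, it is an exact equivalence between monodromic perverse sheaves on a vector bundle and on its dual.
- It preserves singular supports under $T^*E^*=E\times E^*=T^*E$.
- It commutes with $!$-direct image along maps of the base. Up to shift, it turns $!$-direct image along a linear map into pullback along the transpose.
- It sends the $!$-extension to $\mathbb C^p$ of a local system on $(\mathbb C^*)^p$ to the $*$-extension of a local system with inverse monodromies.

For $F$ on $E$, write $\widehat F$ for the sheaf on $E^*$ with $\mathfrak F\widehat F=F$.

### 4.1 Dual strata

For an effective divisor $D$ on $\mathbb P^1$ of degree at most $n+1$, let $\langle D\rangle\subset E^*$ be the annihilator of the forms vanishing on $D$. It has dimension $\deg D$. If $\deg D+\deg D'\le n+1$, then $\langle D\rangle\cap\langle D'\rangle=\langle\min(D,D')\rangle$. So if $\xi$ lies in some $\langle D\rangle$ with $\deg D\le(n+1)/2$, there is a smallest such $D$. Denote it by $\operatorname{div}\xi$.

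Call $\tau=(\lambda,\ell)$ *small* if $\sum(\lambda_i-1)+\ell\le(n+1)/2$. For small $\tau$, let $Y_\tau$ be the set of $\xi$ with
$$\operatorname{div}\xi=D_t:=\sum_i(\lambda_i-1)\,t_i+\ell\cdot\infty$$
for some distinct $t_i\in\mathbb C$. Explicitly,
$$\xi(f)=\sum_i\sum_{k=0}^{\lambda_i-2}c_{ik}f^{(k)}(t_i)+\sum_{k=0}^{\ell-1}c_{\infty k}f_k,$$
with nonzero top coefficient at each point. Thus $Y_\tau$ is an affine open subset of a vector bundle $\mathcal E\to T$. Here $T$ is the configuration space of the $t_i$, in which points with equal $\lambda_i$ are unordered.

As $t$ ranges over $(\mathbb P^1)^r$, the spaces $\langle D_t\rangle$ form a vector bundle that maps properly onto $\overline{Y_\tau}$. By uniqueness of $\operatorname{div}\xi$, the set $Y_\tau$ is open in its closure. Differentiating shows that it is smoothly embedded, with tangent space $\langle\sum\lambda_it_i+\ell\cdot\infty\rangle$.

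The conormal space to $X_\tau$ at a polynomial with multiple roots $t_i$ is $\langle D_t\rangle$. That polynomial annihilates the tangent space just computed. Both conormal varieties are irreducible of dimension $n+1$, so **$X_\tau$ and $Y_\tau$ have the same conormal variety in $E\times E^*$.**

**Lemma 3.** *Let $N\neq0$ have degree at most $d$, let $n\ge4d+1$, and put $F=IC(N_\kappa)$. Every type occurring in $F$ is small. Choose an occurring type $\tau$ that maximizes $(\sum(\lambda_i-1),\,r,\,\ell)$ lexicographically. Then $Y_\tau$ is open in the support of $\widehat F$, and $\widehat F|_{Y_\tau}$ is a nonzero shifted local system.*

*Proof.* By (3), every occurring type satisfies
$$\sum(\lambda_i-1)+\ell\le2d+1,\qquad\sum\lambda_i+\ell\le3d+1.$$
So it is small, and its dual stratum has codimension at least $2$ in $E^*$. Let $Z$ be the union of the closures of these dual strata.

The only other possible component of $SS(F)$ is $T_0^*E$. Hence $\widehat F$ is a shifted local system off $Z$, and it is constant there because $E^*\setminus Z$ is simply connected. Across a subset of codimension at least $2$, the perverse $!$- and $*$-extensions of a constant sheaf are both constant. So this constant sheaf is a direct summand of $\widehat F$. It must vanish, because $F$ has no summand supported at $0$. Thus $\widehat F$ has support $Z$.

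Suppose $Y_\tau$ meets $\overline{Y_{\tau'}}$, where $\tau'$ occurs. Then
$$\sum(\lambda_i-1)t_i+\ell\cdot\infty\ \le\ \sum(\lambda'_i-1)t'_i+\ell'\cdot\infty$$
for some $t'_i\in\mathbb P^1$. Maximality of $\sum(\lambda_i-1)$ forces all $t'_i$ to be finite and the finite parts to be equal. Then $r'\ge r$, so $r'=r$ and $\lambda'=\lambda$. Finally $\ell'\ge\ell$, so $\tau'=\tau$.

Therefore $Y_\tau$ is open in $Z$, and over it $SS(\widehat F)$ is exactly its conormal bundle. This proves the last assertion. ∎

### 4.2 Standard objects

Let $\tau$ be small, let $\epsilon:Y_\tau\to E^*$ be the inclusion, and let $L$ be an irreducible local system on $Y_\tau$. Put
$$P(L)=\mathfrak F(\epsilon_!L[\dim Y_\tau]),\qquad G(L)=\mathfrak F(\epsilon_{!*}L[\dim Y_\tau]).$$
Both are perverse, since $\epsilon$ is affine. The sheaf $G(L)$ is simple. The kernel $R(L)$ of $P(L)\to G(L)$ contains every proper subobject of $P(L)$.

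**Lemma 4.**

(a) *If some $\lambda_i\ge4$, or if $\ell\ge2$, then $P(L)|_{E^\circ}=0$.*

(b) *Let $\lambda=(2^a,3^b)$ and $\ell\le1$. The irreducible $L$ correspond bijectively to irreducible representations $\rho$ of $\Gamma_{a,b}$, together with a scalar $\nu\in\Bbbk^*$ if $\ell=1$. Put $\nu=1$ if $\ell=0$. Then*
$$P(L)|_{E^\circ}=\mathrm{St}_n(\rho)_{\nu\kappa_\rho}[n+1],$$
*where $\kappa_\rho$ is the scalar by which the product of all framing loops acts. Moreover $H^q(f)=0$ for $q\ne a$.*

(c) *In case (b), if $\rho$ is not a seed, then $G(L)|_{E^\circ}=0$.*

*Proof.* Factor $\epsilon$ as $Y_\tau\subset\mathcal E\subset E^*\times T\to E^*$. Up to shift, $P(L)$ is then obtained in three steps:

1. Take the fibrewise transform of the extension by zero of $L$ to $\mathcal E$.
2. Pull back along the smooth map $E\times T\to\mathcal E^*$ that takes the jets of $f$.
3. Push forward to $E$ with compact supports.

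The sheaf on $\mathcal E$ is constant along the coefficients that are not top coefficients. Its transform is therefore supported where
$$f^{(k)}(t_i)=0\quad(k<\lambda_i-2),\qquad f_k=0\quad(k<\ell-1).$$
Under the hypothesis of (a), these equations have no solution with $f\in E^\circ$.

In case (b), rename the points with $\lambda_i=3$ as $s_1,\dots,s_b$. The equations become $f(s_j)=0$. The remaining dual coordinates are $f(t_i)$, $f'(s_j)$ and, if $\ell=1$, $f_0$. The fibrewise transform is the $*$-extension, across the zeros of these coordinates, of a local system on $\mathrm{Fr}_{a,b}\times(\mathbb C^*)^\ell$. This local system defines $\rho$ and $\nu$, and the correspondence is bijective.

The pullback to $E^\circ\times T$ is perverse. It is supported on the family of the spaces $T_f$, which has dimension $n+1+a$. So $P(L)|_{E^\circ}$ has the local system $H^q(f)$ in degree $q-a-n-1$. Perversity forces $H^q(f)=0$ for $q\ne a$. Multiplying $f$ by a scalar multiplies all the labels and $f_0$ by it, which gives the monodromy $\nu\kappa_\rho$.

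For (c), pass to the cover of $T$ on which the points are ordered. There the framing loops are central. By assumption, for some $j$ the invariants of the loop around $c_{j1}=0$ form a nonzero sub-local system $L_1$ of the pullback of $L$. Then $L$ is a quotient of the direct image of $L_1$.

Extend $L_1$ as a local system across $c_{j1}=0$, and let $Q$ be its $!$-direct image to $E^*$. The complex $Q$ is supported on $\overline{Y_\tau}$, and on $Y_\tau$ it is the direct image of $L_1$. So the intermediate extension of $L$ is a composition factor of a perverse cohomology sheaf of $Q$. The extended sheaf is constant along both $c_{j0}$ and $c_{j1}$. As above, $\mathfrak FQ$ is then supported on polynomials with $f(s_j)=f'(s_j)=0$ for some $s_j$. Hence $G(L)|_{E^\circ}=0$. ∎

## 5. Proof of Theorem A

**Construction.** Let $\rho$ be a seed of size $d$. Take $\tau=((2^a,3^b),1)$, which is small. Choose $\nu\ne1$ and let $L$ be the corresponding local system. Let $Z\subset\overline{Y_\tau}$ be the closed subset where $\operatorname{div}\xi$ has fewer than $d$ distinct finite points.

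We claim that $\widehat{R(L)}$ is supported on $Z$. Let $\mathcal E^+\subset\mathcal E$ be the open set where the component of $\xi$ at each of the $d$ finite points is nonzero. The map $\mathcal E^+\to\overline{Y_\tau}\setminus Z$ is finite and surjective, and is an isomorphism over $Y_\tau$. The complement of $Y_\tau$ in $\mathcal E^+$ is the normal crossing divisor $c_{\infty0}\prod_jc_{j1}=0$. The monodromies of $L$ around its branches have no eigenvalue $1$, because $\rho$ is a seed and $\nu\ne1$. So the $!$- and $*$-extensions of $L$ agree outside $Z$, which proves the claim.

Let $\mathrm{St}'\subset\mathrm{St}_n(\rho)$ be the generic stalk of $R(L)$. Its intermediate extension is a subquotient of $R(L)$. The dual stratum of type $((2^d),0)$ is not contained in $Z$, so that type does not occur in this extension. By Lemma 2,
$$u_I\,\mathrm{St}'=0\qquad(|I|=d).\tag{4}$$
Lemma 1 now shows that $V_n(\rho):=\mathrm{St}_n(\rho)/\mathrm{St}'$ is nonzero and satisfies the lower bound in (1). Since $G(L)$ is simple, $V_n(\rho)$ is irreducible and
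$$G(L)=IC\big(V_n(\rho)_{\nu\kappa_\rho}\big).\tag{5}$$

Every proper submodule of $\mathrm{St}_n(\rho)$ is the generic stalk of a proper subobject of $P(L)$: take the preimage of its $*$-extension under $P(L)\to Rj_*j^*P(L)$. So every proper submodule lies in $\mathrm{St}'$.

The type $\tau$ occurs in $G(L)$, so $\deg V_n(\rho)\ge d$ by (3). The type $((2^{d+1}),0)$ is small, and its dual stratum is not contained in $\overline{Y_\tau}$. So it does not occur, and the degree is exactly $d$.

The space $T_f^\circ$ consists of $\binom nb$ copies of the unordered configuration space of $a$ points in the $n$-punctured plane. Each has Euler characteristic $\binom{1-n}a$. The stalks of $R\iota_*\mathrm{ev}_f^*\rho$ outside $T_f^\circ$ have Euler characteristic zero. The vanishing in Lemma 4(b) thus gives
$$\dim\mathrm{St}_n(\rho)=\binom nb\binom{n+a-2}a\dim\rho,$$
which proves the upper bound in (1).

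**Injectivity.** Suppose $V_n(\rho)\cong V_n(\rho')$. Choose $\nu,\nu'\ne1$ with $\nu\kappa_\rho=\nu'\kappa_{\rho'}$. By (5), $G(L)\cong G(L')$. Inverting $\mathfrak F$ shows that the strata and the local systems agree, so $\rho\cong\rho'$.

**Surjectivity.** Let $V$ be irreducible of degree $d$. Then $IC(V_1)$ is simple. By Lemma 3 it equals $G(L)$ for an irreducible local system $L$ on some $Y_\tau$. It is nonzero on $E^\circ$, so by Lemma 4, $L$ comes from a seed $\rho$ and $V$ is a quotient of $\mathrm{St}_n(\rho)$. By (3), $\rho$ has size at most $d$. Hence $V=V_n(\rho)$, and the size is exactly $d$. ∎

## 6. Small dimension forces small degree

The generators need not act semisimply, so counting eigenvalues does not bound the degree. We will find a vector that generates a module of small degree under a smaller braid group. Proposition 6 then spreads this bound to $B_n$.

### 6.1 Spreading a degree bound

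For $J\subset[n]$, let $g_J$ be the shuffle braid that moves the first $|J|$ points, in order, to the positions $J$ through the lower half-plane, while the other points slide along the real axis.

**Lemma 5.** *Let $\rho$ be a seed of size $d$, and let $k\ge\max(3,5d+2)$. There is a $B_{k-1}$-map $\phi:\mathrm{St}_{k-1}(\rho)\to\mathrm{St}_k(\rho)$ such that*
$$\mathrm{St}_k(\rho)=\sum_{p\in[k]}g_{[k]\setminus p}\,\operatorname{im}\phi.$$

*Proof.* Take $f=(x-1)\cdots(x-k)$. For $J\subset[k]$, let $\Omega_J$ be the plane with the closed upward vertical rays from the roots outside $J$ removed. Let $T^J\subset T_f$ be the open set of configurations in $\Omega_J$.

The domain $\Omega_J$ is a disc, on which $\prod_{p\notin J}(x-p)$ has a logarithm. So the compactly supported cohomology of $T^J$ with our coefficients is $H^*(\prod_{p\in J}(x-p))$, compatibly with braids in $\Omega_J$. By Lemma 4(b), it is concentrated in degree $a$ when $|J|\ge4d+1$.

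Define $\phi$ by the inclusion $T^{[k-1]}\subset T_f$. The image of the map induced by $T^{[k]\setminus p}\subset T_f$ is then $g_{[k]\setminus p}\operatorname{im}\phi$.

A configuration has only $d$ points, so any $d+1$ of the sets $T^{[k]\setminus p}$ cover $T_f$. Their intersections are sets $T^J$ with $|J|\ge k-d-1\ge4d+1$. The Mayer–Vietoris spectral sequence for compact supports therefore has a single nonzero row. This gives the required surjectivity. ∎

**Proposition 6.** *Let $\delta\ge0$ and $K=7\delta+3\le n$. Call a vector in a $B_n$-module $V$ **short** if it is fixed by $\sigma_i$ for all $i>4\delta$. Suppose $v\ne0$ is short and the $B_K$-module $\Bbbk[B_K]v$ has degree at most $\delta$. Then $V$ has a nonzero submodule of degree at most $7\delta+1$.*

*Proof.* If $\delta=0$, take $\Bbbk v$. Assume $\delta\ge1$.

*Step 1: a minimal choice.* For a nonzero short $w\in\Bbbk[B_K]v$ and $4\delta\le k\le K$, put
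$$N_w(k)=\Bbbk[B_k]w,\qquad o(w,k)=\max\{|S|:S\subset[k-1],\ \Phi_S(N_w(k))\ne0\}.$$
By (3), $o(w,k)\le2\delta$. By Lemma 2(c), it is nondecreasing in $k$.

Call $(w,k)$ *good* if $5\delta+3+o(w,k)\le k\le K$. The pair $(v,K)$ is good. Let $o_0$ be the least value of $o$ on good pairs, and fix $k$ such that it is attained at a good pair $(w,k+1)$. Then $k\ge5\delta+2+o_0$.

Let $\mathcal W$ be the set of nonzero short $w\in\Bbbk[B_K]v$ with $o(w,k+1)\le o_0$. Every $w\in\mathcal W$ has $o(w,k)=o_0$, since otherwise $(w,k)$ would be good with a smaller value. Choose $w\in\mathcal W$ so that $N=N_w(k)$ has minimal dimension.

Apply Lemma 3 to $F=IC(N_1)$, on polynomials of degree at most $k$, to obtain a type $\tau=(\lambda,\ell)$. Let $S$ index the face of type $(\lambda,0)$ in which the multiple roots come first. Then $S\subset[3\delta-1]$ by (3), and $|S|=o_0$ by the choice of $\tau$ and Lemma 2(b). Put $M=\Phi_S(N)\ne0$.

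*Step 2: every nonzero vector of $M$ lies in $\mathcal W$.* For $i>k$, the generator $\sigma_i$ commutes with $B_k$ and fixes $w$, so it fixes $N$. For $4\delta<i\le k$, we have $\Phi_{S\cup\{i\}}(N_w(k+1))=0$, because $o(w,k+1)\le|S|$. By Lemma 2(d), $\sigma_i$ fixes $\Phi_S(N_w(k+1))$, which contains $M$.

So every $w'\in M$ is short. Also $N_{w'}(k+1)\subset N_w(k+1)$, which gives $o(w',k+1)\le o_0$.

*Step 3: $N$ is a quotient of a standard module.* Choose an irreducible sub-local system $L$ of $\widehat F|_{Y_\tau}$. Since $Y_\tau$ is open in the support, adjunction gives a nonzero map $P(L)\to F$. Let $F_0$ be its image and $N_0\subset N$ its generic stalk. The type $\tau$ occurs in $F_0$, so by Lemma 2,
$$0\ne\Phi_S(F_0)\subset N_0\cap M.$$
Step 2 and the minimality of $\dim N$ give $N_0=N$.

The sheaf $F$ has no nonzero quotient supported outside $E^\circ$, so $F_0=F$. Thus $F$ is a nonzero quotient of $P(L)$ and maps onto $G(L)$. For the same reason, $G(L)|_{E^\circ}\ne0$. By Lemma 4, $\lambda=(2^a,3^b)$ and $N$ is a quotient of $\mathrm{St}_k(\rho)$ for a seed $\rho$. Its size is at most $\delta$ by (3).

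*Step 4: removing one strand.* By (5) and Lemma 2, $\Phi_S(V_{k-1}(\rho))\ne0$. Since $\Phi_S$ preserves surjections, $\Phi_S(\mathrm{St}_{k-1}(\rho))$ is not contained in the unique maximal submodule. It therefore generates $\mathrm{St}_{k-1}(\rho)$.

By functoriality, the image of $\mathrm{St}_{k-1}(\rho)\to\mathrm{St}_k(\rho)\to N$ lies in $N':=\Bbbk[B_{k-1}]M$. Lemma 5 gives
$$N=\sum_{p\in[k]}g_{[k]\setminus p}\,N'.\tag{6}$$
By Step 2, $N'$ is fixed by every $\sigma_i$ with $i\ge k$.

*Step 5: the submodule.* For $J\subset[n]$, put $N(J)=g_JN'$ if $|J|=k-1$, and $N(J)=g_JN$ if $|J|=k$.

Suppose $|J'|=k$, and $J$ is obtained from $J'$ by deleting its $p$-th element. Then $g_{J'}g_{[k]\setminus p}=g_Jh$ for a shuffle $h\in\langle\sigma_i:i\ge k\rangle$. Indeed, both sides are the braid in which three groups of points pass at three different heights. Since $h$ fixes $N'$, equation (6) yields
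$$N(J')=\sum_{J\subset J',\ |J|=k-1}N(J).\tag{7}$$

Let $V'=\sum_{|J|=k-1}N(J)$. There are three cases for a generator $\sigma_i$.

- If $i,i+1\in J$, then $\sigma_ig_J=g_J\sigma_{i'}$ with $i'<|J|$, so $\sigma_i$ preserves $N(J)$.
- If $i,i+1\notin J$, the same identity holds with $i'>|J|$, so $\sigma_i$ fixes $N(J)$ pointwise.
- If $|J|=k-1$ and $J$ contains exactly one of $i,i+1$, then $N(J)\subset N(J\cup\{i,i+1\})\subset V'$ by (7). The middle space is $\sigma_i$-stable by the first case.

Hence $V'$ is a nonzero submodule. If $I$ is sparse of size $k$ and $|J|=k-1$, some pair $\{i,i+1\}$ with $i\in I$ misses $J$. So $u_IV'=0$, and $\deg V'\le k-1\le K-2=7\delta+1$. ∎

### 6.2 Proof of Theorem B

Put $m=\lfloor n/2\rfloor$ and $y_i=\sigma_{2i-1}$ for $i\in[m]$. These elements commute, and every permutation of them is realized by conjugation in $B_n$. Put
$$z_e=(y_1-y_2)(y_3-y_4)\cdots(y_{2e-1}-y_{2e}),\qquad z_0=1.$$

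**Lemma 7.** *If $3e\le m$ and $z_eV\ne0$, then $(\dim V)^2\ge\binom{m-2e}e$.*

*Proof.* The annihilator $\mathfrak a\subset\Bbbk[y_1,\dots,y_m]$ of $V$ is $S_m$-stable. For spaced $I\subset[m-2]$ of size $e$, put
$$h_I=\prod_{i\in I}(y_{i+1}-y_{i+2}),\qquad\partial_I=\prod_{i\in I}\big(1-(i\ \,i{+}1)\big)\in\Bbbk[S_m].$$
By (2), $\partial_{I'}h_I=0$ unless $I'\ge I$. Also $\partial_Ih_I=\prod_{i\in I}(y_{i+1}-y_i)$ is obtained from $z_e$ by permuting variables, so it is not in $\mathfrak a$. Hence the $h_I$ are linearly independent in $\operatorname{End}V$. ∎

Let $V$ be as in Theorem B, and put $e=\lfloor(n+23)/28\rfloor\ge4$. Then $28e-23\le n\le28e+4$, and $m-2e\ge12e-12\ge9e$. So
$$\binom{m-2e}e\ge9^e>2^{n/10}\ge(\dim V)^2.$$
By Lemma 7, $z_eV=0$. Let $\delta\le e-1$ be maximal with $z_\delta V\ne0$. Note that $n\ge28\delta+5$.

The space $z_\delta V$ is stable under the $\sigma_i$ with $i>4\delta$. For two such indices with $|i-i'|\ge2$, the element $z_\delta(\sigma_i-\sigma_{i'})$ is conjugate to $z_{\delta+1}$. So $\sigma_i=\sigma_{i'}$ on $z_\delta V$. Since $n-4\delta\ge5$, all these generators coincide there. Choose a common eigenvector $v$, with eigenvalue $\alpha$, and replace $V$ by $\chi_\alpha^{-1}\otimes V$. Then $v$ is short.

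Let $K=7\delta+3$. The $\sigma_i$ with $i>K$ fix $\Bbbk[B_K]v$. On this space, therefore,
$$\prod_{p=0}^{\delta}(\sigma_{2p+1}-1)=\prod_{p=0}^{\delta}(\sigma_{2p+1}-\sigma_{K+2p+1})=0,$$
because the second product is conjugate to $z_{\delta+1}$. By Proposition 6 and irreducibility,
$$\deg V\le7\delta+1\le(n-1)/4.$$
Theorem A now gives the required form of $V$.

For a seed of size $d\le(n-1)/4$, the bound (1) gives $\dim V\ge\binom{n-2d}d\ge2^d$. In particular $d\le n/20$. On any common eigenvector of $y_1,\dots,y_m$ in the original module, all but at most $d$ of the eigenvalues equal $\alpha$. Since $2d<m$, this determines $\alpha$. Theorem A then determines $\rho$. ∎

## 7. Proof of Corollary C

**Part 1.** For $n\ge500$ we have $\binom{n-6}3\le2^{n/20}$, and $\binom{n-2d}d$ is increasing in $d$ for $d\le n/20$. By Theorem B and (1), the seed has size at most $2$.

Seeds of size at most $1$ are one-dimensional. The group $\Gamma_{1,1}$ is $\mathbb Z^3$, and both $\Gamma_{2,0}$ and $\Gamma_{0,2}$ contain it with index $2$. So $\binom2a\dim\rho\in\{1,2\}$ for seeds of size $2$. The list of dimensions follows from (1).

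**Part 2.** Suppose $c=\operatorname{rank}(\sigma_1-1)$ lies in the stated range. Irreducibility gives $V=\sum_i(\sigma_i-1)V$, so
$$3\le\dim V\le c(n-1)<\binom{n-4}2.$$
Thus $V=\chi_\alpha\otimes V_n(\rho)$ with $\rho$ of size one. On the Burau and Tong–Yang–Ma representations, $\sigma_1-1$ has rank at most $2$. So $c\le2$ if $\alpha=1$, and $c\ge n-4$ otherwise. Both are contradictions.

**Part 3.** Write $V=\chi_\alpha\otimes V_n(\rho)$. We saw in §6.2 that $\alpha$ is an eigenvalue of $\sigma_1$. Suppose $\rho$ has size $2$; smaller sizes are handled in the same way, with fewer parameters.

Choose a common eigenvector $v$ for the subgroup $\mathbb Z^3$. Let its eigenvalues be $\theta_1,\theta_2$ on the two framing loops and $q$ on the full twist of the two points. These three numbers determine the seed up to finitely many choices.

By (4) and the proof of Lemma 1, the class $w(\{1,4\},A,v)$ is nonzero in $V_n(\rho)$. We compute the action of three braids on it.

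- Rotating the first three roots through $2\pi$ multiplies it by $\theta_1^3$ or $\theta_1^2$, according as the first point is a $t$-point or an $s$-point.
- Rotating the next three roots, a braid conjugate to $\omega_3$, likewise multiplies it by $\theta_2^3$ or $\theta_2^2$.
- The braid $\omega_6$ multiplies it by $q\,\theta_1^{m_1}\theta_2^{m_2}$, with $m_1,m_2\in\{5,6\}$.

So the eigenvalues of $\sigma_1,\omega_3,\omega_6$ on $V$ leave finitely many possibilities for $(\alpha,\theta_1,\theta_2,q)$, and hence for $V$.

If those eigenvalues are roots of unity, so are these four numbers. Then $\chi_\alpha$ and $\rho$ have finite image. Normalize the family $(T_f)_{f\in U_n}$ in a finite Galois cover that trivializes $\chi_\alpha\otimes\mathrm{ev}_f^*\rho$. The module $\chi_\alpha\otimes\mathrm{St}_n(\rho)$ is a direct summand of the homology of the resulting algebraic family, relative to the preimage of $T_f\setminus T_f^\circ$. Its quotient $V$ is therefore of geometric origin. ∎
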